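\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\N}{N}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title[Number fields that ramify at a single prime]{On the completions of number fields\\ that ramify at a single prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$ and every number field, we prove that the $p$-adic completions of the maximal extension unramified outside $p$ and infinity have no cyclic extension of degree $p$. This settles the wild part of the question of whether these completions are algebraically closed, and does so using only solvable extensions.
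\end{abstract}

\maketitle

\section{Introduction and statement of main result}

Let $k$ be a number field, $S$ a set of places of $k$ that contains the archimedean places, and $k_S$ the maximal extension of $k$ unramified outside $S$. It is an old problem to determine which local fields occur as completions of subfields of $k_S$. In its strongest form, the problem asks whether the natural map
\begin{equation}\label{loc}
\Gal(\overline{k_v}/k_v)\to \Gal(k_S/k)
\end{equation}
is injective for a finite place $v$ in $S$ (see the discussion of Chenevier in \cite{Ch}). If $S$ is finite, then results of Grunwald--Wang type do not help, since they require ramification at auxiliary primes.

By using automorphic forms, Chenevier and Clozel \cite{CC} proved that (\ref{loc}) is injective if $k=\QQ$ and $S$ contains at least two primes. Their method studies $\ell$-adic representations at a prime different from $\ell$, and so the second prime is essential to it. In another direction, if $p$ is odd and $k$ is a CM field that contains $\mu_p$ and in which every $p$-adic place of the maximal real subfield splits, then the maximal pro-$p$ extension of $k$ unramified outside $p$ is known to realise the maximal pro-$p$ extension of each $p$-adic completion (cf. \cite[Chap. X, \S9]{NSW}). We know of no such CM field that ramifies only at $p$ when $p$ is small.

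In this article we resolve the wild part of the problem at the $p$-adic places. We do this for all $k$ and all $p$, including $p=2$, and with no finite ramification allowed outside $p$. The tame part of the problem is not settled here (see Remark \ref{short}).

To state the result we use the following terminology, in which $p$ is a fixed prime.

\begin{definition}
A finite extension of number fields $L/k$ is \emph{admissible} if it is unramified at every finite place not above $p$ and its Galois closure has solvable Galois group. A finite extension of fields $E/F$ is \emph{$p$-radical} if there is a chain $F=E_0\subseteq\dots\subseteq E_n=E$ in which $E_{i+1}=E_i(y_i)$ with $y_i^p\in E_i^\times$.
\end{definition}

\begin{remark}\label{stable}
If $L/k$ and $L'/L$ are admissible, then so is $L'/k$. If $K/\QQ$ is admissible, then so is $LK/L$ for every number field $L$.
\end{remark}

\begin{example}\label{kummer}
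If a field $F$ of characteristic zero contains $\mu_p$, then every subextension of a finite Galois extension of $F$ of $p$-power degree is $p$-radical, by Kummer theory. For $p=2$ the condition on $F$ is automatic.
\end{example}

\begin{example}\label{regular}
Suppose $p$ does not divide the class number of $\QQ(\mu_p)$, as is the case for all $p<37$. Then the maximal pro-$p$ extension of $\QQ(\mu_p)$ unramified outside $p$ and infinity is totally ramified at $p$, because an inertia subgroup surjects onto the Frattini quotient of its Galois group. Its completion therefore does not even contain the unramified extension of degree $p$. Thus local $p$-extensions cannot in general be realised by global $p$-extensions alone.
\end{example}

\begin{theorem}\label{main}
Let $k$ be a number field and $p$ a prime. For each $p$-adic place $v$ of $k$ fix a $p$-radical extension $E_v$ of $k_v$. Then there exists an admissible extension $L/k$ that has, for every such $v$, a place above $v$ at which its completion is $k_v$-isomorphic to $E_v$.
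\end{theorem}

This determines the kernel of (\ref{loc}) in terms of tame data. For an algebraic extension $M$ of $k$ and a place $w$ of $M$, we write $M_w$ for the union of the completions at $w$ of the finite subextensions of $M/k$.

\begin{corollary}\label{closed}
Assume that $S$ contains all $p$-adic and archimedean places of $k$. Let $M$ be either $k_S$ or the maximal prosolvable extension of $k$ in $k_S$. Let $w$ be a place of $M$ above a $p$-adic place $v$ of $k$, and set $D:=\Gal(M_w/k_v)$. Then the following claims are valid.
\begin{itemize}
\item[(i)] $M_w$ has no cyclic extension of degree $p$.
\item[(ii)] If $T$ is the maximal tamely ramified extension of $k_v$ in $M_w$, then $M_w$ is the maximal pro-$p$ extension of $T$. In particular, {\rm (\ref{loc})} is injective if and only if $(k_S)_w$ contains every tamely ramified extension of $k_v$.
\item[(iii)] For every discrete $p$-primary $D$-module $A$, the inflation map $H^i(D,A)\to H^i(k_v,A)$ is bijective in all degrees $i$. In particular, $D$ has $p$-cohomological dimension two.
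\end{itemize}
\end{corollary}

Theorem \ref{main} also has the following consequence for arbitrary $p$-adic fields.

\begin{corollary}\label{all}
Let $E$ be a finite extension of $\QQ_p$ whose Galois closure has degree $m$. Then $E$ is a completion of a number field that has solvable Galois closure over $\QQ$ and is unramified at every prime not dividing $pm$.
\end{corollary}

For example, every Galois extension of $\QQ_2$ of $2$-power degree is a completion of a number field whose discriminant is, up to sign, a power of $2$. If $m$ is not a power of $p$, then the existence of a field with the stated ramification follows from \cite{CC}, and the new assertion is that it can be chosen to be solvable.

\begin{remark}\label{short}
We do not prove that (\ref{loc}) is injective. By Corollary \ref{closed}(ii), what remains is to realise the tamely ramified extensions of $k_v$. Our method does not do this, since adjoining $\ell$-th roots for a prime $\ell\neq p$ in general introduces ramification at $\ell$.
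\end{remark}

\begin{remark}
Our proof relies on Waldschmidt's lower bound \cite{Wal} for the rank of a matrix of $p$-adic logarithms. The use of such bounds to show that a sufficiently large finitely generated subgroup of a torus is dense is a known technique (see Roy \cite{Roy} for the archimedean case). The point here is that enough \emph{units} can be produced without altering the given completions and without any new ramification outside $p$.
\end{remark}

\section{The proof of Theorem \ref{main}}

To realise the local extension obtained by adjoining a $p$-th root of an element $z$, one would like to approximate $z$ by a global $p$-unit. The obstacle is that the unit rank of a number field is smaller than its degree.

We remove this obstacle by a base change. In \S\ref{aux} we use class fields of cyclotomic fields to construct admissible extensions of $\QQ$ that have a $p$-adic place of degree one and very many complex places. In \S\ref{indep} and \S\ref{dense} we show that, after composing with such a field, the global units generate an open subgroup of the original local units. The finite index that remains is then absorbed, in \S\ref{roots}, by extracting a root of higher order.

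For a number field $L$ we write $U_L$ for its group of units and set
\[ L_p:=L\otimes_\QQ\QQ_p=\prod_{w\mid p}L_w. \]

\subsection{Auxiliary fields}\label{aux}

\begin{lemma}\label{fields}
For all natural numbers $N$ and $r$ there exists an admissible extension $K/\QQ$ with the following properties.
\begin{itemize}
\item[(i)] $[K:\QQ]$ is prime to $N$.
\item[(ii)] There exists an embedding $K\to\QQ_p$.
\item[(iii)] $K$ has at least $r$ complex places.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $2p$ divides $N$. For $n\ge2$ set $F_n:=\QQ(\mu_{p^n})$ and write $h_n$ and $h_n^-$ for its class number and relative class number. Let $A_n$ be the group of ideal classes of $F_n$ that have order prime to $N$ and are inverted by complex conjugation. Since $N$ is even, $A_n$ is a Galois-stable direct factor of the class group, and its order is the prime-to-$N$ part of $h_n^-$.

We use three known facts about the behaviour of these numbers as $n\to\infty$:
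\begin{itemize}
\item[(a)] $\log h_n^-\sim\frac14\varphi(p^n)\log(p^n)$ \cite[Th. 4.20]{Wa2};
\item[(b)] ${\rm ord}_p(h_n)=O(p^n)$, by Iwasawa's formula \cite[Th. 13.13]{Wa2};
\item[(c)] ${\rm ord}_\ell(h_n)$ is bounded for each prime $\ell\ne p$, by Washington's theorem \cite{Wa1}.
\end{itemize}
By (b) and (c), the prime divisors of $N$ contribute $O(p^n)$ to $\log h_n^-$. Hence (a) implies that $\#A_n\to\infty$. We fix $n$ with $\#A_n\ge 2r+1$ and set $A:=A_n$.

Let $H$ be the unramified abelian extension of $F_n$ that corresponds to the quotient $A$ of the class group. Then $H/\QQ$ is Galois and admissible, and we identify $A$ with the normal subgroup $\Gal(H/F_n)$ of $G:=\Gal(H/\QQ)$. The prime $p$ is totally ramified in $F_n$, and the prime ideal above it is principal and so splits completely in $H$. The decomposition subgroup $\Delta\subseteq G$ of a $p$-adic place of $H$ therefore maps isomorphically onto $\Gal(F_n/\QQ)$, so that $G=A\rtimes\Delta$.

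Set $K:=H^\Delta$. This field has degree $\#A$, which proves (i). It is a decomposition field at $p$, which proves (ii).

The real places of $K$ correspond to the fixed points on $G/\Delta$ of a complex conjugation $\tau\in G$. The group $A$ acts simply transitively on $G/\Delta$, and $\tau a\tau^{-1}=a^{-1}$ for $a\in A$. Thus, if $\tau$ fixes both $x$ and $ax$, then $a^2=1$, and so $a=1$ since $\#A$ is odd. It follows that $K$ has at most one real place, and this proves (iii).
\end{proof}

\subsection{Units with independent conjugates}\label{indep}

\begin{lemma}\label{units}
Let $L'/K$ be an extension of number fields of degree $d$, and assume that $K$ has at least $n+1$ complex places. Then there exist $u_1,\dots,u_n$ in $U_{L'}$ for which the $dn$ numbers $\sigma(u_j)$, where $\sigma$ runs over the $K$-embeddings $L'\to\overline K$, are multiplicatively independent.
\end{lemma}

\begin{proof}
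Let $\widetilde L$ be the Galois closure of $L'/K$, and set $\Gamma:=\Gal(\widetilde L/K)$ and $\Gamma':=\Gal(\widetilde L/L')$. Write $Y$ for the $\QQ$-vector space with basis the archimedean places of $\widetilde L$.

By Dirichlet's unit theorem, the $\QQ[\Gamma]$-modules $(\QQ\otimes U_{\widetilde L})\oplus\QQ$ and $Y$ become isomorphic over $\RR$, and so they are isomorphic. Each complex place of $K$ contributes a direct summand $\QQ[\Gamma]$ to $Y$. Since $\QQ[\Gamma]$ is semisimple and has $\QQ$ as a direct summand, it follows that $\QQ\otimes U_{\widetilde L}$ contains a free $\QQ[\Gamma]$-module of rank $n$.

We choose units $\varepsilon_1,\dots,\varepsilon_n$ of $\widetilde L$ that give a basis of this module and set $u_j:=\N_{\widetilde L/L'}(\varepsilon_j)$. If $\sigma$ is the restriction of $\gamma\in\Gamma$, then
\[ \sigma(u_j)=\prod_{\delta\in\gamma\Gamma'}\delta(\varepsilon_j). \]
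These elements are independent because distinct cosets $\gamma\Gamma'$ are disjoint.
\end{proof}

\subsection{Density of units after base change}\label{dense}

We write $\log$ for the $p$-adic logarithm on the units of the valuation ring of $\overline{\QQ_p}$. Its kernel is the group of roots of unity. The only result from transcendence theory that we need is the following.

\begin{theorem}[Waldschmidt]\label{wald}
Let $X$ be a $d\times n$ matrix whose entries are $p$-adic logarithms of algebraic numbers that are $p$-adic units. If these $dn$ entries are linearly independent over $\QQ$, then $X$ has rank at least $dn/(d+n)$.
\end{theorem}

This is a special case of \cite[Th. 2.1.p]{Wal} (see also the exposition in \cite{Da}). Indeed, that result shows that if the rank is smaller, then there are $P\in{\rm GL}_d(\QQ)$ and $Q\in{\rm GL}_n(\QQ)$ for which $PXQ$ has a zero block of size $d'\times n'$ with $d'/d+n'/n>1$. Such a block is non-empty, and any of its entries gives a non-trivial rational relation between the entries of $X$.

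\begin{proposition}\label{open}
Let $L$ be a number field of degree $d$. Then there exist an admissible extension $L'/L$ and a homomorphism of $L$-algebras $\lambda:L'\to L_p$ for which the following claims are valid.
\begin{itemize}
\item[(i)] The closure of $\lambda(U_{L'})$ is open in $L_p^\times$.
\item[(ii)] The rank of $U_{L'}$ is greater than $3d$.
\end{itemize}
\end{proposition}

\begin{proof}
Set $n:=3d^2+1$. Let $K$ be the field given by Lemma \ref{fields} with $N=d$ and $r=n+1$, and fix an embedding $\iota:K\to\QQ_p$. Since the degrees of $L$ and $K$ are coprime, $L':=L\otimes_\QQ K$ is a field of degree $d$ over $K$. It is admissible over $L$ by Remark \ref{stable}. We set $\lambda:={\rm id}_L\otimes\iota$.

Choose $u_1,\dots,u_n$ in $U_{L'}$ as in Lemma \ref{units}. These units are independent and $n>3d$, which proves (ii).

To prove (i), we extend $\iota$ to an embedding $\overline K\to\overline{\QQ_p}$. The composites of $\lambda$ with the $d$ homomorphisms of $\QQ_p$-algebras $L_p\to\overline{\QQ_p}$ are then precisely the maps $\iota\circ\sigma$, where $\sigma$ runs over the $K$-embeddings $L'\to\overline K$. Under the resulting isomorphism $L_p\otimes_{\QQ_p}\overline{\QQ_p}\cong\overline{\QQ_p}^{\,d}$, the elements $\log\lambda(u_j)$ of $L_p$ therefore correspond to the columns of the matrix
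\[ X:=\bigl(\log\iota(\sigma(u_j))\bigr)_{\sigma,j}. \]
The entries of $X$ are linearly independent over $\QQ$ since the numbers $\sigma(u_j)$ are multiplicatively independent. As $n>d(d-1)$, Theorem \ref{wald} gives
\[ {\rm rank}(X)\ge\frac{dn}{d+n}>d-1. \]
Hence the elements $\log\lambda(u_j)$ span $L_p$ over $\QQ_p$.

Now the logarithm maps the open subgroup $V:=1+p^2(\OO_L\otimes\ZZ_p)$ of $L_p^\times$ isomorphically onto $p^2(\OO_L\otimes\ZZ_p)$. After replacing each $u_j$ by a positive power, we may assume that $\lambda(u_j)\in V$. The closed subgroup generated by the elements $\lambda(u_j)$ then corresponds to the $\ZZ_p$-span of their logarithms. This span is open, and so (i) follows.
\end{proof}

\subsection{Extracting roots}\label{roots}

We can now realise one step of a $p$-radical tower at all $p$-adic places simultaneously.

\begin{proposition}\label{step}
Let $L$ be a number field. For each $p$-adic place $w$ of $L$ fix an element $y_w$ of $\overline{L_w}$ with $y_w^p\in L_w^\times$. Then there exists an admissible extension $L''/L$ that has, for every such $w$, a place above $w$ at which its completion is $L_w$-isomorphic to $L_w(y_w)$.
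\end{proposition}

\begin{proof}
Set $d:=[L:\QQ]$ and $z:=(y_w^p)_w\in L_p^\times$. Fix $L'$ and $\lambda=(\lambda_w)_w$ as in Proposition \ref{open}, and write $W$ for the group $\OO_{L'}[1/p]^\times$.

The closure $C$ of $\lambda(W)$ contains an open subgroup of the compact group $\prod_w\OO_{L_w}^\times$. It also contains the $p$-units of $L$, whose valuations form a subgroup of finite index in $\prod_w\ZZ$. Hence $C$ has finite index in $L_p^\times$. We write this index as $p^cm$, with $m$ prime to $p$, and set $q:=p^{c+1}$.

The subgroup $\lambda(W)(L_p^\times)^q$ is open, hence closed, and so contains $C$. There are therefore $u\in W$ and $t=(t_w)_w\in L_p^\times$ with
\begin{equation}\label{approx}
z^{p^cm}=\lambda(u)\,t^q.
\end{equation}

We claim that $u$ can be chosen outside $W_{\rm tor}W^p$. To see this, write $W=W_{\rm tor}\times W_0$ with $W_0$ free, and let $W_1$ be the kernel of the map $W_0\to L_p^\times/(L_p^\times)^q$ induced by $\lambda$. The target of this map is a finite abelian $p$-group whose $p$-rank is at most
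\[ \sum_{w\mid p}\bigl([L_w:\QQ_p]+2\bigr)\le3d. \]
The same bound holds for the $p$-rank of $W_0/W_1$. Since $W_0$ has rank greater than $3d$, there is an element $\varepsilon$ of $W_1$ that does not belong to $W_0^p$. At least one of $u$ and $u\varepsilon$ lies outside $W_{\rm tor}W^p$, and each satisfies (\ref{approx}) for a suitable $t$. This proves the claim.

For such a choice of $u$, neither $u$ nor $-u$ is a $p$-th power in $L'$. In particular, if $p=2$, then $u\notin-4(L')^4$. Capelli's criterion \cite[Chap. VI, Th. 9.1]{La} therefore shows that $x^q-u$ is irreducible over $L'$, and so
\[ L'':=L'[x]/(x^q-u) \]
is a field. The discriminant of $x^q-u$ is a $p$-unit and its Galois group is solvable. Hence $L''/L'$, and so also $L''/L$, is admissible.

Finally, for each $w$ set $\theta_w:=y_w^mt_w^{-1}$. Then (\ref{approx}) gives $\theta_w^q=\lambda_w(u)$, and so $\lambda_w:L'\to L_w$ extends to an embedding $L''\to\overline{L_w}$ that sends $x$ to $\theta_w$. This embedding defines a place of $L''$ above $w$ whose completion is $L_w(\theta_w)=L_w(y_w^m)$. Since $m$ is prime to $p$ and $y_w^p\in L_w$, this field is equal to $L_w(y_w)$.
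\end{proof}

\subsection{Completion of the proof}

For each $p$-adic place $v$ of $k$ we fix a chain
\[ k_v=E_{v,0}\subseteq\dots\subseteq E_{v,n}=E_v,\qquad E_{v,i+1}=E_{v,i}(y_{v,i}),\quad y_{v,i}^p\in E_{v,i}^\times. \]
By inserting trivial steps we may assume that $n$ is independent of $v$.

Suppose that $L_i/k$ is admissible and has, for each $v$, a place $w_v$ above $v$ at which its completion is identified with $E_{v,i}$ over $k_v$. For $i=0$ one can take $L_0=k$. We apply Proposition \ref{step} to $L_i$, with $y_{w_v}=y_{v,i}$ for each $v$ and with $y_w=1$ at all other $p$-adic places $w$. By Remark \ref{stable}, the resulting field $L_{i+1}$ has the same property with $i$ replaced by $i+1$. The field $L:=L_n$ is then as required, and this proves Theorem \ref{main}.

\subsection{The proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{closed}]
Since $M$ contains $\mu_p$, claim (i) asserts that every element $z$ of $M_w^\times$ is a $p$-th power. Choose a finite extension $L$ of $k$ in $M$ with $z\in L_w$. By Proposition \ref{step}, there is an admissible extension $L''/L$ and a place $w''$ of $L''$ above $w|_L$ for which $z$ is a $p$-th power in $L''_{w''}$. The field $L''$ embeds into $M$ over $L$. Since $M/L$ is Galois, the embedding can be chosen so that $w$ induces $w''$. This proves (i).

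The group $\Gal(M_w/T)$ is a wild inertia group, and so $M_w$ is contained in the maximal pro-$p$ extension of $T$. If this inclusion were strict, then $M_w$ would have a cyclic extension of degree $p$, contrary to (i). This proves the first assertion of (ii). The second follows because $\overline{k_v}$ is a pro-$p$ extension of the maximal tamely ramified extension of $k_v$.

To prove (iii), set $J:=\Gal(\overline{k_v}/M_w)$. Then $H^1(J,\ZZ/p\ZZ)$ vanishes by (i). Since $M_w$ contains $\mu_{p^\infty}$, its degree over $k_v$ is divisible by $p^\infty$, and so $J$ has $p$-cohomological dimension at most one \cite[Th. 7.1.8]{NSW}. It follows that $H^j(J,A)=0$ for all $j>0$ and all $p$-primary modules $A$ on which $J$ acts trivially. The Hochschild--Serre spectral sequence now shows that inflation is bijective. The final assertion holds since $k_v$ has $p$-cohomological dimension two, $\mu_p$ is a $D$-module and $H^2(k_v,\mu_p)\neq0$.
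\end{proof}

\begin{proof}[Proof of Corollary \ref{all}]
Let $\widetilde E$ be the Galois closure of $E/\QQ_p$ and $T$ its maximal tamely ramified subextension. Write $e$ and $f$ for the ramification index and residue degree of $T/\QQ_p$, so that $ef$ divides $m$. For each natural number $a$ write $R_a$ for the unramified extension of $\QQ_p$ of degree $a$.

The field $T$ is generated over $R_f$ by an $e$-th root of $p\zeta$, for some root of unity $\zeta\in R_f$ of order prime to $p$. Since $T/R_f$ is Galois, $R_f$ contains $\mu_e$. Thus $\zeta$ is an $e$-th power in $R_{ef}$, and so $T\subseteq R_{ef}(p^{1/e})$.

For each prime $\ell\ne p$, the residue degree of $p$ is unbounded in the cyclotomic $\ZZ_\ell$-extension of $\QQ$. We can therefore choose a finite abelian extension $B$ of $\QQ$ that ramifies only at primes $\ell\neq p$ dividing $ef$, and in which the residue degree of $p$ is divisible by the prime-to-$p$ part of $ef$. Set $k:=B(\mu_p,p^{1/e})$ and fix a $p$-adic place $v$ of $k$.

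Then $Tk_v$ is contained in $R_{ef}k_v$, which has $p$-power degree over $k_v$. Hence $\widetilde Ek_v/k_v$ is Galois of $p$-power degree, and so is $p$-radical by Example \ref{kummer}. Theorem \ref{main} gives an admissible extension $L/k$ that has $\widetilde Ek_v$ as a completion.

The Galois closure $\widetilde L$ of $L$ over $\QQ$ is solvable and unramified at all primes not dividing $pm$, and it has a $p$-adic place $w$ with $E\subseteq\widetilde L_w$. Regard $\Gal(\widetilde L_w/E)$ as a subgroup of the decomposition group of $w$ in $\Gal(\widetilde L/\QQ)$. Its fixed field in $\widetilde L$ has completion $E$ at the place below $w$, as required.
\end{proof}

\end{document}
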